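\documentclass{amsart}
\usepackage{amsfonts, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\D{\mathcal{D}}
\def\F{\mathcal{F}}
\def\Hh{\mathcal{H}}
\def\K{\mathcal{K}}
\def\U{\mathcal{U}}
\def\V{\mathcal{V}}
\def\Cset{\mathbb{C}}
\def\Rset{\mathbb{R}}
\def\Zset{\mathbb{Z}}
\def\cc{\mathbf{c}}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\de{\delta}
\def\De{\Delta}
\def\la{\lambda}
\def\si{\sigma}
\def\ze{\zeta}
\def\Om{\Omega}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Hom}{Hom}

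\begin{document}

\title{Twisted Sectors and Modular Invariance without Rationality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{sintro}
A conformal net describes a unitary two-dimensional conformal field theory
by its algebras of local observables \cite{KL}. Unlike a vertex algebra, it
records the whole theory and not only the holomorphic fields.

The observables fixed by a finite group $G$ of automorphisms of a net $\A$
form the \emph{orbifold} $\A^G$. For a theory with no nontrivial
superselection sectors, orbifold theory rests on three predictions
\cite{DHVW, DVVV}. First, every automorphism $g$ has exactly one irreducible
$g$-twisted representation $\Hh_g$. Second, these contain all irreducible
representations of $\A^G$. Third, their spectrum is discrete, and the traces
$Z(g,h;\tau)$ over $\Hh_g$ of the automorphisms $h$ commuting with $g$ satisfy
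\begin{equation}\label{intro}
Z\Bigl(g,h;\frac{a\tau+b}{c\tau+d}\Bigr)=\la\,Z(g^ah^c,g^bh^d;\tau),
\qquad |\la|=1 .
\end{equation}

Bakalov and Kac \cite{BK} classified the twisted modules attached to
finite order isometries of a lattice, as a step toward the characters of
lattice orbifolds and their modular transformations. Dong, Li and Mason
\cite{DLM} proved \eqref{intro}, up to constants, for finite groups acting
on holomorphic $C_2$-cofinite vertex operator algebras. Finite orbifolds of
completely rational chiral nets were treated in \cite{X1, KLX, M}, and
Riesen \cite{R} has recently shown that all finite orbifolds of strongly
rational vertex operator algebras are strongly rational. These results
require a rational chiral algebra. The theories for which orbifolds were
invented, such as strings on a generic torus, are not rational. In general
the chiral algebra may be too small to detect $g$, it gives no differential
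equation for the traces, and the properties of $\Hh_g$ are usually postulated.

In this paper we prove the three predictions with no rationality assumption
and, for the first and third, for automorphisms of any order. The main result is
Theorem~\ref{tmain}. We assume only that the untwisted partition function
converges and that Haag duality holds for two intervals. The theorem gives
the exact rate at which states become equidistributed among the
representations of $G$ (Corollary~\ref{cequi}). It applies to the lattice
theories of all signatures and at all points of their moduli spaces
(Proposition~\ref{platt}).

The proof attaches to the vacuum an element $x$ of the noncommutative
$L^4$ space of a two-interval algebra. One may think of $x$ as a quarter of
a torus. Discreteness of the twisted spectrum is then H\"older's inequality,
and the transformation $\tau\mapsto-1/\tau$ is the cyclicity of the trace of
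four copies of $x$. One side of this identity is computed by M\"obius
symmetry. The other side is additive and multiplicative on Virasoro
representations, so it can be read off from the twisted sectors of the
$E_8$ lattice.

The relation between two-interval duality and the untwisted case of
\eqref{intro} was derived by the replica method in \cite{BCKLM}; see
\cite{U} for defect lines on the replica torus. We use an operator identity
of Buchholz, D'Antoni and Longo \cite{BDL}. Product states with geometric
modular flow, their spatial derivative, and tensor products of Virasoro nets
are used in a similar way by Xu \cite{X2} to study mutual information.
Section~\ref{stw} adapts arguments from \cite{KLM, M, BDH}, and for finite
groups its conclusions are close to those of \cite{M}. The main new
results are in Section~\ref{spart}.

\section{Preliminaries on Conformal Nets}\label{sprel}
This section fixes notation and lists the known results that we use.
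Hilbert spaces are separable, and inner products are linear in the second
variable. Recall that all nonzero normal representations of a type III
factor on such spaces are unitarily equivalent.

\subsection{Conformal Nets}
Let $\D$ be the group of diffeomorphisms of $\Rset$ that commute with
translation by $2\pi$. A pair $\ga=(\ga_+,\ga_-)\in\D\times\D$ acts on the
cylinder $\Rset\times S^1$ through the coordinates $\theta+t$ and $\theta-t$.
We embed $\D$ diagonally, so that it preserves the circle $t=0$.

By a \emph{conformal net} we mean an irreducible local conformal net $\A$ on
the cylinder in the sense of \cite[Section 2]{KL}, acting on a space
$\Hh\ne\Cset$. It has a vacuum vector $\Om$ and a projective representation
$U$ of $\D\times\D$, with central charges $\cc=(c,\bar c)$ and Hamiltonians
$L_0,\bar L_0\ge0$. Chiral nets are included as the case $\bar c=0$.

An \emph{interval} is an open interval $I\subset\Rset$ of length less than
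$2\pi$. We write $\A(I)=\A(I+2\pi)$ for the algebra of the double cone based
on $I$, and $I'$ for a complementary interval. Supports are understood
modulo $2\pi$. The following properties are standard; see
\cite[Section 2]{KL} and the references there.

\smallskip
(N1) Each $\A(I)$ is a type III factor, and $\A(I)'=\A(I')$.

(N2) If $\ga_+I=\ga_-I=J$, then $U(\ga)\A(I)U(\ga)^*=\A(J)$. The $U(\ga)$
with $\ga$ supported in $I$ generate a subalgebra $\V(I)\subset\A(I)$. The net
$\V=\V_\cc$ is the tensor product of the Virasoro nets with central charges
$c$ and $\bar c$. We denote its vacuum space by $\Hh_\cc$.

(N3) The vacuum is cyclic and separating for each double cone $O$. Its
modular group is the one-parameter group $U(\Lambda_O(-2\pi t))$ of M\"obius
boosts of $O$, and this group fixes only the multiples of $\Om$.
\smallskip

These imply \emph{additivity}: $\A(I)$ is generated by the $\A(K)$ for any
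cover of $I$ by subintervals $K$. Indeed, these algebras generate $U(\ga)$
for every $\ga\in\D$ with compact support in $I$. Hence they generate $\A(J)$
for every $J$ with $\bar J\subset I$, and then $\A(I)$ by continuity of $U$.

An \emph{automorphism} of $\A$ is a unitary $g$ that fixes $\Om$, commutes
with $U$ and normalizes every $\A(I)$. We write $g(a)=gag^*$. If $g\ne1$, it
acts on $\A(I)$ by an outer automorphism, since the vacuum state has trivial
centralizer by (N3).

\subsection{Representations of the Virasoro Net}\label{svir}
Every locally normal representation $\K$ of $\V$ carries a projective
representation $U_\K$ of $\D\times\D$, equal to the image of $U(\ga)$ when
$\ga$ is supported in an interval \cite{DFK, H}. It is a true representation
on the two M\"obius subgroups, and $L_0,\bar L_0\ge0$ \cite{W}.

We call $\K$ \emph{ordinary} if its character
\[
\chi_\K(y)=\Tr_\K e^{-2\pi(y_+L_0+y_-\bar L_0)},\qquad y=(y_+,y_-),
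\]
is finite for all $y_\pm>0$. By \cite[Propositions 2.1, 2.2]{C}, an ordinary
representation is a direct sum of tensor products of two irreducible lowest
weight modules. It is therefore determined by $\cc$ and $\chi_\K$.

A \emph{frame} on an interval $I$ is a choice of $\ga\in\D\times\D$. It gives
a vector $\Om_I=U(\ga)\Om$ and, on every $\K$, a positive operator $\de_I$:
\[
\de_I^{it}=U_\K(\ga)\,U_\K(\Lambda_O(-2\pi t))\,U_\K(\ga)^*,\qquad
O=\ga_+^{-1}I\times\ga_-^{-1}I .
\]
On $\Hh$ this is the modular operator of $(\A(I),\Om_I)$.

\begin{lemma}\label{lbdl}
Let $I,J$ have disjoint closures on the circle and the same frame $\ga$.
There are numbers $y_\pm>0$, depending only on $I,J,\ga_\pm$, with the
following property. On every $\K$ there is a bounded operator $X$ such that
\begin{equation}\label{bdl}
\langle\xi',\xi\rangle=\langle\de_J^{1/4}\xi',X\de_I^{1/4}\xi\rangle
\end{equation}
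for all $\xi,\xi'$ in the respective domains, and $X^*X$ is conjugate to
$e^{-2\pi(y_+L_0+y_-\bar L_0)}$ by some $U_\K(\ga')$. As $\ga$ varies, every
pair $y_\pm>0$ occurs.
\end{lemma}
\begin{proof}
For one M\"obius group, \cite[Theorem 2.3, Proposition 3.1]{BDL} state that
$\de_{J'}^{1/4}\de_I^{-1/4}$ is defined on a core for $\de_I^{-1/4}$ and equals
$e^{-sL_0}$ up to M\"obius unitaries on both sides. Here $s$ is a function of
the cross ratio of the endpoints and takes all positive values. Since
$\de_{J'}=\de_J^{-1}$, this gives \eqref{bdl}. Apply it to the two commuting
M\"obius groups in turn, first for vectors with compact joint spectral support.
\end{proof}

\subsection{Compact Complete Nets}
Put $I_k=((k-1)\pi/2,k\pi/2)$ for $k\in\Zset$, and
\[
M=\A(I_1)\vee\A(I_3).
\]

\begin{definition}
A conformal net is \emph{compact} if $\Hh$ is an ordinary representation of
$\V$. It is \emph{complete} if $M'=\A(I_2)\vee\A(I_4)$.
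\end{definition}

Completeness says that the $\mu$-index of \cite{KLM, KL} equals $1$. By (N2)
it holds for every division of the circle into four intervals. Both
properties pass to tensor products. By Lemma~\ref{lbdl} and
\cite[Propositions 5.2, 5.3]{BDL}, a compact net is \emph{split}:
$\A(I)\vee\A(J)=\A(I)\bar\otimes\A(J)$ when $I,J$ have disjoint closures.
The chiral net of the lattice $E_8$ is compact and complete \cite{DX}, and so
is its mirror image.

\subsection{Noncommutative $L^p$ Spaces}
We use the Haagerup spaces $L^p(N)$ of a factor $N$ \cite{Te}. Products obey
H\"older's inequality, the functional $\tr$ on $L^1(N)$ is cyclic, and
automorphisms of $N$ act compatibly on all these spaces. The algebra $N$ acts
on $L^2(N)$ from the left, and its commutant acts by right multiplications.

Let $\rho,\si\in L^1(N)$ be the densities of faithful normal states, the second
viewed as a state on the commutant. Their spatial derivative $\De$ is given by
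$\De^{it}\xi=\rho^{it}\xi\si^{-it}$. It implements the modular group on $N$ and
the inverse modular group on $N'$, and
\begin{equation}\label{lp}
\De^{1/4}(a\si^{1/2})=\rho^{1/4}a\si^{1/4},\qquad
\De^{-1/4}(\rho^{1/4}x)=x\si^{1/4}
\end{equation}
for $a\in N$ and $x\in L^4(N)$. The second formula follows from the first by
pairing with the core $\rho^{1/4}N\si^{1/4}$ of $\De^{-1/4}$. Finally,
$\rho^{1/4}N_+\rho^{1/4}$ is dense in the self-dual cone $L^2(N)_+$.

\section{Twisted Representations}\label{stw}
Here we construct the twisted sectors and show that they contain all
representations of the orbifold. From now on $\A$ is compact and complete.

\subsection{Definition and First Consequences}\label{sdef}
\begin{definition}
A \emph{$g$-twisted representation} of $\A$ is a family of unital normal
representations $\pi_I$ of the $\A(I)$ on one space $\K$, compatible with
inclusions of intervals in $\Rset$, such that $\pi_{I+2\pi}=\pi_I\circ g$. It
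is \emph{dual} if $\pi_I(\A(I))'=\pi_{I'}(\A(I'))$ for all $I$.
\end{definition}

The images of disjoint intervals commute, by additivity. A dual
representation is irreducible. Since $g$ fixes $\V$, every twisted
representation is an untwisted representation of $\V$. If $\ga_+I=\ga_-I=J$,
then
\begin{equation}\label{cov}
\Ad U_\K(\ga)\circ\pi_I=\pi_J\circ\Ad U(\ga).
\end{equation}
Indeed, $\ga$ is the product of an element that preserves $I$ and of diagonal
elements close to the identity. It suffices to treat each factor. Such a
factor has the form $\ga'\ga''$, where $\ga'$ is supported in an interval
containing $\bar I\cup\bar J$ and $\ga''$ is supported in $I'$, and then
\eqref{cov} is clear. This argument also applies to representations of $\V$.
By \eqref{cov}, duality need only be checked for one interval.

\begin{lemma}\label{lmod}
Let $\pi$ be dual, let $I$ have a frame, and let $v\colon\Hh\to\K$ be a unitary
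with $vav^*=\pi_{I'}(a)$ for $a\in\A(I')$. Then $\al=\Ad v^*\circ\pi_I$ is an
automorphism of $\A(I)$. Identify $\Hh$ with $L^2(\A(I))$ so that
$\Om_I=\rho_I^{1/2}$. Then
\[
\de_I^{1/4}\,va\Om_I=v\bigl(\al(\rho_I)^{1/4}a\rho_I^{1/4}\bigr),
\qquad a\in\A(I).
\]
\end{lemma}
\begin{proof}
The first claim is duality. Transport the state of $\Om_I$ to $\pi_I(\A(I))$
and to $\pi_{I'}(\A(I'))$. The results do not depend on the lifts of the
intervals, because the state is $g$-invariant. Let $D$ be their spatial
derivative. By \eqref{cov}, $\de_I^{it}$ and $D^{it}$ induce the same
automorphisms of a factor and of its commutant. Hence $\de_I=\kappa D$ with
$\kappa>0$.

Let $\ga$ be the frame, and let $r$ be a M\"obius half-turn that exchanges $O$
with its causal complement. By \eqref{cov}, $U_\K(\ga r\ga^{-1})$ exchanges the
two states, so it conjugates $D$ to $D^{-1}$. It also conjugates $\de_I$ to
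$\de_I^{-1}$. Thus $\kappa=1$, and we apply \eqref{lp}.
\end{proof}

Let $\pi$ be dual and $g$-twisted, and let $k\in\{1,2\}$. Choose unitaries
$v_k,w_k\colon\Hh\to\K$ that intertwine the actions of $\A(I_k')$ and of
$\A(I_{k+2}')$, respectively. Here both complements are lifted so as to contain
$I_{k+1}$. By duality, the unitary $W_k=w_k^*v_k$ normalizes each $\A(I_j)$.
The twisting condition gives
\begin{equation}\label{W}
\Ad W_k=\id\ \text{ on }\A(I_{k+1}),\qquad \Ad W_k=g\ \text{ on }\A(I_{k+3}).
\end{equation}

\subsection{Uniqueness and Existence}
Put $K=(-\pi/8,5\pi/8)\supset\bar I_1$. We use the following observation.
Suppose that $0\ne m\in M$ and $mb=b'm$ for certain pairs $b,b'\in\A(K)$. By
the split property, a suitable slice $s=(\id\otimes\phi)(m)$, with $\phi$
normal on $\A(I_3)$, is a nonzero element of $\A(I_1)$ satisfying the same
relations.

\begin{lemma}\label{luniq}
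If $\pi$ is a dual $g$-twisted representation, then every $g$-twisted
representation $\tilde\pi$ is a multiple of $\pi$.
\end{lemma}
\begin{proof}
It suffices to find a nonzero intertwiner. Choose unitaries
$t_1,t_3\colon\K\to\tilde\K$ that intertwine on $I_1'$ and on $I_3'$. Then
$u=t_1^*t_3$ commutes with the images of $\A(I_2)$ and $\A(I_4)$. Conjugation
by $v_1$ carries each $\A(I_j)$ onto its image under $\pi$. By completeness,
$u\in\pi(M)$.

For $a\in\A(K)$, the operator $\be(a)=t_1^*\tilde\pi_K(a)t_1$ lies in
$\pi_K(\A(K))$ by duality, and $u\pi_K(a)=\be(a)u$. Slicing gives
$0\ne s\in\pi(\A(I_1))$ with $s\pi_K(a)=\be(a)s$. Now $t_1s$ intertwines on $K$
and on $I_1'$, hence everywhere by additivity.
\end{proof}

\begin{lemma}\label{lglue}
Suppose that compatible normal representations $\pi_L$, with
$\pi_{L+2\pi}=\pi_L\circ g$, are given for the intervals $L$ of length less than
$\varepsilon$. Suppose that their images commute for intervals with disjoint
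closures on the circle. Then they extend to a $g$-twisted representation.
\end{lemma}
\begin{proof}
For $\ga\in\D$ supported in an interval $L_1$ shorter than $\varepsilon/4$, put
$u(\ga)=\pi_{L_1}(U(\ga))$. If $L$ is shorter than $\varepsilon/4$, then
\[
\Ad u(\ga)\circ\pi_L=\pi_{\ga L}\circ\Ad U(\ga).
\]
Indeed, either $L$ and a lift of $L_1$ lie in one interval shorter than
$\varepsilon$, or both sides equal $\pi_L$. Given $I$, choose a product
$\ga=\ga_n\cdots\ga_1$ of such elements with $\ga I$ shorter than $\varepsilon$.
Put $u=u(\ga_n)\cdots u(\ga_1)$ and
$\pi_I=\Ad u^*\circ\pi_{\ga I}\circ\Ad U(\ga)$. This agrees with $\pi_L$ for all
sufficiently short $L\subset I$. The rest follows from additivity.
\end{proof}

\begin{proposition}\label{pexist}
Every automorphism $g$ has a unique irreducible $g$-twisted representation
$(\pi^g,\Hh_g)$. It is dual, and every $g$-twisted representation is a multiple
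of it.
\end{proposition}
\begin{proof}
By Lemma~\ref{luniq}, we need only construct a dual representation.

1. Let $\B=\A\otimes\A$. Let the first factor of $\B(K)$ act on $\Hh$ as usual,
and the second after rotation by $\pi$. By the split property this is a normal
representation, so it equals $\Ad V$ for a unitary
$V\colon\Hh\otimes\Hh\to\Hh$. Choose a unitary $W$ that implements $g\otimes\id$
on $\A(I_2)\vee\A(I_4)$. Define
\[
\pi_L=\Ad V\quad(L\subset K),\qquad
\pi_L=\Ad(WV)\circ(g^{-1}\otimes1)\quad(L\subset(\pi/2,2\pi)).
\]
The two formulas agree on $(\pi/2,5\pi/8)$. For $L\subset(-\pi/8,0)$ they give
$\pi_{L+2\pi}=\pi_L\circ(g^{-1}\otimes g)$.

Let $I_1\subset J\subset K$. By completeness,
$V\B(J')V^*=(\A(J)\vee\A(J+\pi))'$ is generated by the algebras of a subinterval
of $I_2$ and a subinterval of $I_4$. So it is normalized by $W$, and
$\pi_{J'}(\B(J'))=\pi_J(\B(J))'$. Take $J$ halfway between $I_1$ and $K$. Two
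short intervals either lie both in $K$, or both in $I_1'$, or one in $J$ and one
in $J'$. Hence Lemma~\ref{lglue} applies. We get a dual
$(g^{-1}\otimes g)$-twisted representation $\pi$ of $\B$.

2. Let $N_1,N_2$ be the von Neumann algebras generated in $\pi$ by the two
factors of $\B$. They commute and generate $B(\Hh)$. Consider the representation
$\pi\otimes\pi$ of $\A^{\otimes4}$, and its composition with the exchange of the
first and third factors. Both are dual and have the same twist, so they are
equivalent by Lemma~\ref{luniq}. Restricting the equivalence to the first two
factors gives $B(\Hh)\simeq N_2\bar\otimes N_1$. Thus $N_1,N_2$ are type I
factors, and $\pi=\pi^1\otimes\pi^2$. The representation $\pi^2$ is $g$-twisted,
and it is dual by the commutation theorem for tensor products.
\end{proof}

If $h$ commutes with $g$, then $\pi^g\circ h$ is again $g$-twisted. Hence there
is a unitary $\hat h$ on $\Hh_g$, unique up to a phase, such that
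\begin{equation}\label{hat}
\hat h\,\pi^g_I(a)\,\hat h^*=\pi^g_I(h(a)).
\end{equation}
It commutes with $\V$. By \eqref{cov} we may take
$\hat g=e^{2\pi i(L_0-\bar L_0)}$ on $\Hh_g$.

\subsection{Representations of the Orbifold}
Let $G$ be a finite group of automorphisms. The algebras $\A^G(I)=\A(I)^G$ form
a conformal net on $\Hh^G$. We use a standard fact on crossed products. If a
finite group acts outerly on a factor $N$ and is implemented by unitaries $u_k$,
then
\begin{equation}\label{cross}
(N^G)'=\bigoplus_{k\in G}u_kN' .
\end{equation}

\begin{proposition}\label{porb}
The commutant of $\A^G$ on $\Hh_g$ has the basis $\hat h$, $h\in C_G(g)$, so it
is a twisted group algebra $R_g$. The representations $\Hom_{R_g}(E,\Hh_g)$,
where $g$ runs over representatives of the conjugacy classes and $E$ over the
simple $R_g$-modules, are irreducible and inequivalent. Every locally normal
representation of $\A^G$ is a direct sum of these.
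\end{proposition}
\begin{proof}
1. Let $t\colon\Hh_g\to\Hh_{g'}$ intertwine $\A^G$. By \eqref{cross}, for each
$I$ there is a unique decomposition $t=\sum_kt_k$ in which $t_k$ intertwines
$\pi^g_I$ with $\pi_I^{g'}\circ k$. By uniqueness it does not depend on $I$. The
representation $\pi^{g'}\circ k$ is irreducible and $k^{-1}g'k$-twisted. So the
space of possible $t_k$ has dimension one if $g'=kgk^{-1}$ and is zero
otherwise. This proves the first two claims.

2. Let $\varpi$ be a nonzero representation of $\A^G$ on $\K$. It remains to find
a nonzero intertwiner from $\K$ to some $\Hh_g$. Choose unitaries
$t_1,t_3\colon\Hh^G\to\K$ that intertwine on $I_1'$ and on $I_3'$. By (N1) for
$\A^G$, we have
\[
u:=t_3^*t_1\in\A^G(I_2'),\qquad
\be(a):=t_1^*\varpi_K(a)t_1\in\A^G(K)\quad(a\in\A^G(K)).
\]
Moreover $u$ commutes with $\A^G(I_4)$, and $u\be(a)=au$. These relations take
place in the algebra of the interval $(-\pi,5\pi/8)$, so they hold on $\Hh$ too.

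Thus $u$ commutes with $\A(I_2)\bar\otimes\A^G(I_4)$. Let $v_g,W_g$ be the
operators $v_1,W_1$ for $\pi^g$. By \eqref{W} and \eqref{cross},
$u=\sum_gW_gm_g$ with $m_g\in M$. For $a\in\A(K)$ we have
$W_g^*aW_g=v_g^*\pi^g_K(a)v_g\in\A(K)$. The sum
$\sum_gW_g(\A(K)\vee\A(I_3))$ is direct, again by \eqref{cross}. Therefore
\[
m_g\be(a)=v_g^*\pi^g_K(a)v_g\,m_g,\qquad a\in\A^G(K).
\]
Slice a nonzero $m_g$ to get $0\ne s\in\A(I_1)$. Then $v_gst_1^*$ intertwines on
$K$ and on $I_1'$, and it is nonzero because $s\Om\ne0$.
\end{proof}

\section{Twisted Partition Functions}\label{spart}
We now study the spectrum of $\Hh_g$. We compute one trace in two ways, using
the pair $I_1,I_3$ (the first channel) and the pair $I_2,I_4$ (the second
channel).

\subsection{Choice of Frames}\label{sframes}
Fix $y=(y_+,y_-)$ with $y_\pm>0$. Give $I_1$ and $I_3$ a common frame $\ga$ that
realizes $y$ in Lemma~\ref{lbdl}, and put $\eta=U(\ga)\Om$. For any frame on
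$I_j$, let $f_j$ be the pair of vector fields whose flow is implemented by
$\de_{I_j}^{it}$.

We choose frames on $I_2$ and $I_4$ so that $f_j=-f_{j+1}$ near each common
endpoint. To do this, work in one chirality and conjugate by $\ga$, so that
$f_1,f_3$ are M\"obius fields. Take M\"obius maps from $I_2$ onto $I_1'$ and onto
$I_3'$. They fix the left and the right endpoint of $I_2$, respectively, and
carry its boost field to $-f_1$ and to $-f_3$. Any diffeomorphism with these two
germs is a suitable frame on $I_2$. The case of $I_4$ is the same. The fields
$f_1,-f_2,f_3,-f_4$ now patch to a pair $f$ of smooth vector fields on the
circle. These choices do not depend on $\A$.

Let $\varphi$ be the product of the states of $\Om_{I_1}$ and $\Om_{I_3}$ on $M$.
Let $\varphi'$ be the product of the states of $\Om_{I_2}$ and $\Om_{I_4}$ on
$M'$. Identify $\Hh$ with $L^2(M)$. Let $\rho,\si$ be the densities of
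$\varphi,\varphi'$, and let $\De$ be their spatial derivative. The flow of $f$ is
implemented by $e^{itT(f)}$, where $T(f)$ is the smeared stress tensor. It acts
on each $\A(I_j)$ as $\De^{it}$ does. Since $M$ is a factor,
\begin{equation}\label{geom}
\De=\mathrm{const}\cdot e^{T(f)} .
\end{equation}

For a unitary $u$ that normalizes $M$, let $\rho_u$ and $\si_u$ be the densities
of $\varphi\circ\Ad u$ and $\varphi'\circ\Ad u$.

\subsection{Discreteness of the Spectrum}
Take $v_1,w_1,W_1$ for $\pi^g$ as in Section~\ref{sdef}, with $v_1=w_1=1$ if
$g=1$. For $a=v_1a_0$ and $b=w_1b_0$, where $a_0\in\A(I_1)$ and $b_0\in\A(I_3)$,
put
\[
[a]=\de_{I_1}^{1/4}a\Om_{I_1},\qquad [b]=\de_{I_3}^{1/4}b\Om_{I_3},\qquad
m=W_1^*b^*a=(W_1^*b_0^*W_1)\,a_0\in M .
\]

\begin{lemma}\label{ltheta}
There is a unitary $\Theta_1$ from $L^2(M)$ onto the Hilbert--Schmidt operators
on $\Hh_g$ that sends $\rho_{W_1}^{1/4}m\rho^{1/4}$ to the operator
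$\xi\mapsto\langle[b],\xi\rangle[a]$.
\end{lemma}
\begin{proof}
The automorphisms of Lemma~\ref{lmod} are $\al_1=\Ad W_1^*$ on $\A(I_1)$ and
$\al_3=\Ad W_1$ on $\A(I_3)$. Write $\rho=\rho_1\otimes\rho_3$. In
$L^2(\A(I_1))\otimes L^2(\A(I_3))$ we have
\[
\rho_{W_1}^{1/4}m\rho^{1/4}
=\al_1(\rho_1)^{1/4}a_0\rho_1^{1/4}\otimes
\al_3^{-1}\bigl(\al_3(\rho_3)^{1/4}b_0\rho_3^{1/4}\bigr)^* .
\]
By Lemma~\ref{lmod}, the first factor is the image of $[a]$ under a unitary, and
the second is the image of $[b]$ under an antiunitary.
\end{proof}

\begin{lemma}\label{lx}
We have $\eta=\rho^{1/4}x$ for some $x\in L^4(M)$.
\end{lemma}
\begin{proof}
Take $g=1$. The operator $X$ of Lemma~\ref{lbdl} is Hilbert--Schmidt, by
compactness. Put $z=\Theta_1^{-1}(X^*)$. Then \eqref{bdl} gives
$\langle\eta,m\eta\rangle=\langle z,\rho^{1/4}m\rho^{1/4}\rangle$, first for
elementary tensors and then for all $m\in M$. By self-duality of the cone,
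$z\ge0$, and $\eta\eta^*=\rho^{1/4}z\rho^{1/4}$. So $\eta$ and
$\rho^{1/4}z^{1/2}$ define the same state of $M$. Hence they differ by a partial
isometry of $M'$, that is, by right multiplication by some $p\in M$. Put
$x=z^{1/2}p$.
\end{proof}

Define $\ze=x\si^{1/4}$. By \eqref{lp} and \eqref{geom},
\begin{equation}\label{zeta}
\ze=\De^{-1/4}\eta=\mathrm{const}\cdot e^{-T(f)/4}U(\ga)\Om .
\end{equation}
If $u$ normalizes $M$, then $u^*\xi=\theta(\xi)p$ on $L^2(M)$, where
$\theta=\Ad u^*$ and $p\in M$ is unitary. Put $x_u=\theta(x)p$. Since
$\rho_u=\theta(\rho)$ and $\si_u=p^*\theta(\si)p$, we have
\[
u^*\eta=\rho_u^{1/4}x_u,\qquad u^*\ze=x_u\si_u^{1/4},\qquad \|x_u\|_4=\|x\|_4 .
\]
Thus for two such unitaries $u,u'$ and for $m\in M$,
\begin{align}
\label{ch1}
\langle u^*\eta,\,m\,u'^*\eta\rangle
&=\langle x_ux_{u'}^*,\ \rho_u^{1/4}m\rho_{u'}^{1/4}\rangle,\\
\label{ch2}
\langle u^*\ze,\,(u'^*\ze)\,m\rangle
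&=\langle x_{u'}^*x_u,\ \si_{u'}^{1/4}m\si_u^{1/4}\rangle .
\end{align}

\begin{proposition}\label{pdisc}
For every automorphism $g$ we have $\chi_{\Hh_g}(y)\le\chi_\Hh(y)$. In particular
$\Hh_g$ is an ordinary representation of $\V$.
\end{proposition}
\begin{proof}
Let $X_1$ be the operator of Lemma~\ref{lbdl} on $\Hh_g$. Then
\[
\langle[b],X_1[a]\rangle=\langle b\eta,a\eta\rangle=\langle W_1^*\eta,m\eta\rangle .
\]
By \eqref{ch1} and Lemma~\ref{ltheta},
\begin{equation}\label{X1}
X_1^*=\Theta_1(x_{W_1}x^*).
\end{equation}
Hence $\chi_{\Hh_g}(y)=\|x_{W_1}x^*\|_2^2\le\|x\|_4^4$, with equality for $g=1$.
\end{proof}

\subsection{The Crossing Identity}
Let $h$ commute with $g$. In the second channel we use $\pi^h$, with its
operators $v_2,w_2,W_2$. The algebra $M'$ is the opposite of $M$. So
Lemma~\ref{ltheta}, with products read in reverse order, gives a unitary
$\Theta_2$ onto the Hilbert--Schmidt operators on $\Hh_h$. Define $X_2$ by
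\begin{equation}\label{X2}
X_2^*=\Theta_2(x^*x_{W_2}).
\end{equation}
By \eqref{ch2}, for $a\in v_2\A(I_2)$ and $b\in w_2\A(I_4)$,
\begin{equation}\label{form}
\langle b\ze,a\ze\rangle
=\langle\de_{I_4}^{1/4}b\Om_{I_4},\,X_2\,\de_{I_2}^{1/4}a\Om_{I_2}\rangle .
\end{equation}

\begin{proposition}\label{pcross}
There is a number $\la$ of modulus one, independent of $y$, such that
\[
\Tr_{\Hh_g}(X_1\hat hX_1^*)=\la\,\Tr_{\Hh_h}(\hat g^*X_2X_2^*).
\]
\end{proposition}
\begin{proof}
By \eqref{W}, $W_1$ acts trivially on $\A(I_2)$ and as $g$ on $\A(I_4)$, while
$W_2$ acts trivially on $\A(I_3)$ and as $h$ on $\A(I_1)$. Put
\[
Y_1=W_1\,(v_1^*\hat hv_1h^*)\,W_2,\qquad Y_2=(g\,w_2^*\hat g^*w_2)\,W_2W_1 .
\]
The factors in parentheses lie in $\A(I_1)$ and in $\A(I_4)$, respectively, by
\eqref{hat} and (N1). We claim that for $k=1,2$,
\begin{equation}\label{Y}
\Ad Y_k=\Ad(W_2W_1)\ \text{ on }M,\qquad \Ad Y_k=\Ad(W_1W_2)\ \text{ on }M'.
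\end{equation}
For $Y_1$ this is clear except on $\A(I_1)$. There we write
$Y_1=w_1^*\hat hv_1(h^*W_2)$. The last factor acts trivially, and
$v_1a_0v_1^*=\pi^g_{I_1}(W_1a_0W_1^*)$. So $Y_1a_0Y_1^*=h(W_1a_0W_1^*)$, as
required. For $Y_2$ the claim is clear except on $\A(I_4)$. There we write
$Y_2=gw_2^*\hat g^*v_2W_2$. Conjugation by $\hat g^*v_2W_1$ acts on $\A(I_4)$ as
conjugation by $v_2$, and $Y_2=gw_2^*(\hat g^*v_2W_1)$; thus
$Y_2b_0Y_2^*=g(W_2b_0W_2^*)$, as required.

By \eqref{Y}, $Y_1$ and $Y_2$ differ by a phase. They were defined without
frames, so this phase does not depend on $y$. The states of the vectors
$\Om_{I_j}$ are invariant under $g$ and $h$. Hence
\[
\rho_{W_2}=\rho,\quad \rho_{Y_1}=\rho_{W_1},\qquad
\si_{W_1}=\si,\quad \si_{Y_2}=\si_{W_2}.
\]

In the first channel, replace $a$ by $\hat hah^*\in v_1\A(I_1)$. This replaces
$[a]$ by $\hat h[a]$, and
\[
b^*\hat hah^*=b_0^*Y_1a_0W_2^*=Y_1\,(W_1^*b^*a)\,W_2^* .
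\]
So \eqref{ch1} gives $(X_1\hat h)^*=\Theta_1(x_{Y_1}x_{W_2}^*)$. In the second
channel, replace $b$ by $\hat gbg^*\in w_2\A(I_4)$. In the same way
\[
(\hat gbg^*)^*a=g(b_0^*)\,Y_2a_0W_1^*=Y_2\,(W_2^*b^*a)\,W_1^*,
\]
and \eqref{ch2} gives $(\hat g^*X_2)^*=\Theta_2(x_{W_1}^*x_{Y_2})$. Taking inner
products with \eqref{X1} and \eqref{X2}, we find
\[
\Tr(X_1\hat hX_1^*)=\tr(x_{W_2}\,x_{Y_1}^*\,x_{W_1}\,x^*),\qquad
\Tr(\hat g^*X_2X_2^*)=\tr(x_{Y_2}^*\,x_{W_1}\,x^*\,x_{W_2}).
\]
These agree up to the phase relating $Y_1$ and $Y_2$.
\end{proof}

\subsection{A Multiplicative Function on Virasoro Representations}
By Lemma~\ref{lbdl}, the left side of the crossing identity is the trace of
$\hat h\,e^{-2\pi(y_+L_0+y_-\bar L_0)}$. To compute the right side, we first show
that $X_2$ depends only on the action of $\V$.

Call $\cc\ne(0,0)$ \emph{admissible} if the vector
$\ze_\cc=e^{-T(f)/4}U(\ga)\Om$ is defined in $\Hh_\cc$. The net
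$\V_{\cc_1+\cc_2}$ is the Virasoro subnet of $\V_{\cc_1}\otimes\V_{\cc_2}$, and
stress tensors add. So $\cc_1+\cc_2$ is admissible if and only if $\cc_1$ and
$\cc_2$ are, and then $\ze_{\cc_1+\cc_2}=\ze_{\cc_1}\otimes\ze_{\cc_2}$ up to a
phase. By \eqref{zeta}, the central charge of a compact complete net is
admissible. The $E_8$ nets show that $(1,0)$ and $(0,1)$ are admissible.

Let $\K$ be a representation of $\V_\cc$ with $\cc$ admissible. For $I=I_2$ or
$I_4$, let $\K(I)$ be the space of bounded operators $\Hh_\cc\to\K$ that
intertwine $\V(I')$. Let $\K^0(I)$ consist of those $a$ for which
$[a]=\de_I^{1/4}a\Om_I$ is defined. Both spaces are invariant under
$\Ad\de_I^{it}$. For $a\in\K(I)$, the averages
\[
a_n=\sqrt{n/\pi}\int e^{-nt^2}\de_I^{it}a\de_I^{-it}\,dt
\]
converge strongly to $a$. They satisfy $[a_n]=P_na\Om_I$, where $P_n$ is a bounded
injective function of $\de_I$. The vector $\Om_I$ is cyclic for $\V(I)$ and for
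$\V(I')$, and $\K(I)$ contains a unitary. So $a\mapsto[a]$ is injective with dense
range. Consider the densely defined form
\[
B_\K([b],[a])=\langle b\ze_\cc,a\ze_\cc\rangle,\qquad
a\in\K^0(I_2),\ b\in\K^0(I_4).
\]
If it is given by a Hilbert--Schmidt operator $X_\K$, put $F(\K)=\|X_\K\|_2^2$.
Otherwise put $F(\K)=\infty$. Taking $a=b=1$ shows that $F(\Hh_\cc)>0$.

\begin{lemma}\label{lF}
\textup{(i)} The form $B_\K$ is block diagonal for direct sums, and
$F(\bigoplus\K_i)=\sum F(\K_i)$.

\textup{(ii)} $F(\K_1\otimes\K_2)=F(\K_1)F(\K_2)$, where $0\cdot\infty=0$.

\textup{(iii)} $X_2=C\,X_{\Hh_h}$, where $C>0$ does not depend on $h$.
\end{lemma}
\begin{proof}
We begin with two remarks. First, to check that $B_\K$ is given by a bounded
operator $X$, it suffices to take $a,b$ in $\si$-weakly dense subspaces of
$\K^0(I_2)$, $\K^0(I_4)$ that are invariant under the flows. Indeed, integration
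gives the identity for $a_n,b_n$. Both sides are then separately $\si$-weakly
continuous in $a$ and $b$, so it holds for all $a,b$. Now let $n\to\infty$.

Second, let $\mathcal C$ be any conformal net with Virasoro subnet $\V$, and let
$e$ be the projection onto $\Hh_\cc$. By (N3) and Takesaki's theorem \cite{T2},
$e\,\mathcal C(I)e=\V(I)e$ and $\V(I')=\mathcal C(I')\cap\{e\}'$. Hence $\V(I')'$
is generated by $\mathcal C(I)$ and $e$, and $\mathcal C(I)e$ is $\si$-weakly
dense in $\V(I')'e$. Consequently, if $\K$ is a possibly twisted representation of
$\mathcal C$ and $v$ is a unitary intertwiner of $\mathcal C(I')$, then the
restriction of $v\,\mathcal C(I)$ to $\Hh_\cc$ is dense in $\K(I)$.

Part (i) follows from the first remark. For (ii), take
$\mathcal C=\V_{\cc_1}\otimes\V_{\cc_2}$. The restrictions of the operators
$a_1\otimes a_2$, with $a_i\in\K_i^0(I)$, span a dense invariant subspace, and on
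it the form is $B_{\K_1}\otimes B_{\K_2}$. For (iii), take $\mathcal C=\A$. The
spaces $v_2\A(I_2)$ and $w_2\A(I_4)$ are invariant by \eqref{cov}, and we use
\eqref{zeta} and \eqref{form}.
\end{proof}

We write $1/y=(1/y_+,1/y_-)$.

\begin{proposition}\label{pF}
Let $\cc$ be the central charge of $\A$. There is a constant $0<C<\infty$ such
that $F(\K)=C\chi_\K(1/y)$ for every ordinary representation $\K$ of $\V_\cc$.
\end{proposition}
\begin{proof}
1. For $d\ge0$, let $\F_d$ be the Fock representation of one current with lowest
weight $d$. Its central charge is $(1,0)$. Comparing characters gives
$\F_d\otimes\F_{d'}\simeq\F_0\otimes\F_{d+d'}$.

Consider the $E_8$ net and its inner automorphisms $h_v$, $v\in\Rset^8$, which act
on the charge $\al\in E_8$ by $e^{2\pi i(v|\al)}$. The $h_v$-twisted sector is
obtained by shifting the currents by a constant. As a Virasoro representation it
is
\[
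\Hh_{h_v}=\bigoplus_{\al\in E_8}\F_{|\al+v|^2/2}\otimes\F_0^{\otimes7}.
\]
By Lemma~\ref{lF}, $0<F(\F_0)<\infty$, and $\psi(d)=F(\F_d)/F(\F_0)$ is finite
with $\psi(d+d')=\psi(d)\psi(d')$. Apply Proposition~\ref{pcross} with $g=1$ and
$h=h_v$, and transform its left side by Poisson summation. Taking absolute values,
we get
\[
\sum_{\al\in E_8}\psi\bigl(|\al+v|^2/2\bigr)
=C_1\sum_{\al\in E_8}e^{-\pi|\al+v|^2/y_+},
\]
with $C_1>0$ independent of $v$. So $\psi$ is bounded and does not vanish
identically on $d>0$. Being multiplicative, it has the form $\psi(d)=e^{-sd}$, and
$s>0$ by convergence. Comparing Fourier coefficients in $v$ gives
\begin{equation}\label{fock}
F(\F_d)=e^{-2\pi d/y_+}F(\F_0).
\end{equation}
The mirror net gives the same formula, with $y_-$, for the Fock representations
$\bar\F_d$ of central charge $(0,1)$.

2. Put $\mathcal G=\F_1^{\otimes2}\otimes\bar\F_1^{\otimes2}$. For ordinary $\K$,
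the representation $\K\otimes\mathcal G$ has central charges $c+2,\bar c+2>1$, and
all its lowest weights $d,\bar d$ are positive. Its irreducible summands are
therefore products $\mathcal M_{d,\bar d}$ of two Verma modules. For any two such
summands, coming from the same $\K$ or not, characters show that
\[
\mathcal M_{d,\bar d}\otimes\F_{d'}\otimes\bar\F_{\bar d'}\simeq
\mathcal M_{d',\bar d'}\otimes\F_d\otimes\bar\F_{\bar d}.
\]
By \eqref{fock}, the ratio of $F(\mathcal M_{d,\bar d})$ to the character of
$\mathcal M_{d,\bar d}$ at $1/y$ is independent of $d,\bar d$. By Lemma~\ref{lF},
and since $0<F(\mathcal G)<\infty$, we get $F(\K)=C\chi_\K(1/y)$ with
$C\in[0,\infty]$ independent of $\K$. The case $\K=\Hh$ shows that $0<C<\infty$.
\end{proof}

\subsection{Modular Transformations}
For commuting automorphisms $g,h$, define
\[
Z(g,h;\tau,\bar\tau)=\Tr_{\Hh_g}\hat h\,
e^{2\pi i\tau(L_0-c/24)}e^{-2\pi i\bar\tau(\bar L_0-\bar c/24)} .
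\]
We take $\hat h=h$ when $g=1$, and $\hat h=1$ when $h=1$. By
Proposition~\ref{pdisc}, this is a holomorphic function of independent variables
$\tau$ and $\bar\tau$ in the upper and lower half-planes. We can now state and
prove the main theorem.

\begin{theorem}\label{tmain}
Let $\A$ be a compact complete conformal net.

\textup{(i)} Every automorphism $g$ has a unique irreducible $g$-twisted
representation $\Hh_g$, and every $g$-twisted representation is a multiple of it.

\textup{(ii)} The operator $L_0+\bar L_0$ has discrete spectrum with finite
multiplicities on $\Hh_g$, and $\chi_{\Hh_g}(y)\le\chi_\Hh(y)$ for all $y$.

\textup{(iii)} Let $g,h$ commute, and let
$A=\left(\begin{smallmatrix}k&l\\m&n\end{smallmatrix}\right)\in SL_2(\Zset)$.
There is a constant $\la$ of modulus one such that
\[
Z(g,h;A\tau,A\bar\tau)=\la\,Z(g^kh^m,g^lh^n;\tau,\bar\tau).
\]
Moreover, $Z(1,g;-1/\tau,-1/\bar\tau)=Z(g,1;\tau,\bar\tau)$.

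\textup{(iv)} For a finite group $G$ of automorphisms, the representations of
$\A^G$ are completely reducible. There are finitely many irreducible ones, and they
are the multiplicity spaces in the $\Hh_g$ listed in Proposition~\ref{porb}. Their
normalized characters converge and span an $SL_2(\Zset)$-invariant space.
\end{theorem}
\begin{proof}
Parts (i) and (ii) are Propositions \ref{pexist} and \ref{pdisc}.

For (iii), write $Z(g,h;y)$ for the value at $\tau=iy_+$, $\bar\tau=-iy_-$, and put
$Z(y)=Z(1,1;y)$. The space $\Hh_h$ is the direct sum of the eigenspaces of $\hat g$,
which are ordinary representations of $\V$. Apply Lemma~\ref{lF} and
Proposition~\ref{pF} to each of them. Proposition~\ref{pcross} becomes
\begin{equation}\label{R}
Z(g,h;y)=\la\,R(y)\,Z(h,g^{-1};1/y),
\end{equation}
where $R(y)>0$ does not depend on $g,h$, and the phase $\la$ does not depend on
$y$. The case $g=h=1$ gives $R(y)=Z(y)/Z(1/y)$. In particular $R(1/y)=R(y)^{-1}$.

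To find $R$, apply \eqref{R} to $\A\otimes\A$, whose function is $R^2$. Take $g=1$
and let $h$ be the exchange of the factors, so that the left side is $Z(2y)$. The
$h$-twisted sector is the usual one \cite{BDM, LX}. It acts on $\Hh$, with the two
copies of $\A(I)$ moved to $I/2$ and $I/2+\pi$ by diffeomorphisms equal on $I$ to
$\theta/2$ and $\theta/2+\pi$. It is normal by the split property and irreducible by
additivity. Its Virasoro generators are $\frac12L_{2n}+\de_{n,0}\,c/16$, and
similarly for $\bar L_n$. So its partition function at $1/y$ is $Z(1/(2y))$, and
\[
R(2y)=R(y)^2 .
\]
Using this twice,
\[
R(y)^{-1}=R(1/y)=R(1/(2y))^2=R(2y)^{-2}=R(y)^{-4}.
\]
Hence $R=1$. By analytic continuation, \eqref{R} gives (iii) for
$A=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. When $g=1$ we have
$Y_1=Y_2=W_2$, so that $\la=1$. For
$A=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, (iii) holds because
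$e^{2\pi i(L_0-\bar L_0)}$ implements $g$ on $\Hh_g$. These matrices generate
$SL_2(\Zset)$.

By Proposition~\ref{porb} and the character theory of $R_g$, the irreducible
characters of $\A^G$ span the same space as the $Z(g,h)$ for commuting $g,h\in G$.
So (iv) follows from (ii) and (iii).
\end{proof}

The next statement was derived in the physics literature from the assumption that
twisted sectors exist \cite{PS}; see also \cite{HO}.

\begin{corollary}\label{cequi}
Let $H=L_0+\bar L_0$ and $g\ne1$. The lowest eigenvalue $d_g$ of $H$ on $\Hh_g$ is
positive. If $n_g$ is its multiplicity, then
\[
0<\frac{\Tr_\Hh g\,e^{-\be H}}{\Tr_\Hh e^{-\be H}}\sim n_g\,e^{-4\pi^2d_g/\be}
\qquad(\be\to0).
\]
In particular, for finite $G$, the Gibbs weight of the states in an irreducible
representation $E$ tends to $(\dim E)^2/|G|$, with an error exponentially small
in $1/\be$.
\end{corollary}
\begin{proof}
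By Theorem~\ref{tmain}(iii), only $d_g>0$ needs proof. Otherwise $\Hh_g$ contains a
M\"obius invariant unit vector $\xi$. By \eqref{cov} and (N3), its state on each
$\A(I)$ is the vacuum state. So $a\Om\mapsto\pi^g_I(a)\xi$ defines an isometry
$t_I$ of $\Hh$ into $\Hh_g$. We have $t_I=t_J$ for $I\subset J$, so $t_I$ is
independent of $I$. But $t_{I+2\pi}=t_Ig$, which forces $g=1$.
\end{proof}

\begin{remark}
For finite $G$, the phases $\la$ are expected to come from a class in
$H^3(G,U(1))$, as in the chiral case. We have not identified them in this way, and
we do not discuss the local extensions of $\A^G$.
\end{remark}

\subsection{Lattice Theories}
We close by checking the hypotheses for the basic irrational examples. Let $Q$ be
an even unimodular lattice in $\mathfrak h=\Rset^{p,q}$, with an arbitrary splitting
of $\mathfrak h$ into positive and negative parts. The lattice net $\A_Q$
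(cf.\ \cite{AGT}) acts on the sum of the Fock spaces with charges in $Q$, so it is
compact. The algebra $\A_Q(I)$ is generated by unitaries $e(\phi)$ that represent
projectively the smooth loops $\phi$ in $\mathfrak h/2\pi Q$ supported in $I$. Its
neutral part is the current algebra $\U(I)$, generated by the loops of winding
number zero.

\begin{proposition}\label{platt}
The net $\A_Q$ is complete.
\end{proposition}
\begin{proof}
Let $a\in\A_Q(I_4')$ commute with $\A_Q(I_2)$. We must show that $a\in M$. We may
assume that $a$ has a definite charge. After multiplying by a loop supported in
$I_1$, we may assume that $a\in\U(I_4')$.

By Araki's duality theorem \cite{A}, $\U(I_4')\cap\U(I_2)'$ is the second
quantization of the space of $H^{1/2}$ functions that vanish on $I_4$ and are
constant on $I_2$. So it is generated by $N=\U(I_1)\vee\U(I_3)$ and the commuting
unitaries $e(v\phi_0)$, $v\in\mathfrak h$. Here $\phi_0$ is a smooth function equal
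to $1$ near $\bar I_2$ and to $0$ near $\bar I_4$.

The automorphism that inserts a charge $\mu\in\mathfrak h$ in $I_2$ fixes $N$ and
multiplies $e(v\phi_0)$ by $e^{i(\mu|v)}$. Hence this algebra is the crossed product
$N\rtimes\mathfrak h$, and these automorphisms form the dual action
\cite[Section X.2]{T2}. The element $a$ is fixed by all $\mu\in Q$, since those
automorphisms are implemented in $\A_Q(I_2)$. By the Galois correspondence for dual
actions \cite{T1}, $a$ lies in the algebra generated by $N$ and the $e(v\phi_0)$
with $v\in2\pi Q^*=2\pi Q$. For such $v$, the loop $v\phi_0$ is a product of loops
supported in $I_1$ and in $I_3$. Thus $a\in M$.
\end{proof}

So Theorem~\ref{tmain} applies to every automorphism group of $\A_Q$. This includes
the nonabelian and asymmetric ones, and those that occur only at irrational points
of the moduli space.

\medskip
\noindent\textbf{Correction.} In the proof of Proposition~\ref{pcross}, the formula
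$Y_2=gw_2^*\hat g^*v_2W_2$ should read $Y_2=gw_2^*\hat g^*v_2W_1$, as in the
sentence that follows it.

\end{document}
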